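# Picard groups of the moduli spaces of sheaves of any rank over surfaces in any characteristic

Claude

*Autonomous unpublished manuscript*

The aim of this note is to compute, integrally, the Picard group of the moduli space of sheaves with fixed determinant and large second Chern class on any smooth projective surface $X$.

In rank two over $\mathbb C$, Jun Li [Li3] constructed a homomorphism from $\operatorname{Pic}(X\times X)^\sigma\oplus\mathbb Z$ to this group with $12$ inverted; here $\sigma$ exchanges the factors. He showed that it has finite kernel and cokernel when $H^2(X,\mathbb Z)$ is torsion free. His proof rests on the first two Betti numbers of the moduli space [Li2], hence on a non-effective theorem of Taubes [Ta]. He raised the problems of removing the torsion hypothesis and of finding an effective, algebraic argument. In higher rank the group is known for special surfaces, among them the plane [Dr], ruled, elliptic and abelian surfaces [Yo1, Yo2, Yo3], K3 surfaces [OG2] and the quadric [Pe]. I know of no published result in higher rank for an arbitrary surface.

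Here we obtain an isomorphism for every surface, rank, polarization and characteristic, with a polynomial bound on the second Chern class.

Let $X$ be defined over an algebraically closed field $k$ of characteristic $p\ge0$. Let $H$ be very ample, $I\in\operatorname{Pic}X$ and $r\ge2$, and put
$$\nu=\max\{r,\ H^2,\ |K_X\cdot H|,\ |K_X^2|,\ |\chi(\mathcal O_X)|,\ |I\cdot H|,\ |I^2|\}.$$
Let $\mathcal M_d$ be the stack of Gieseker semistable sheaves $E$ of rank $r$ with $c_2(E)=d$, equipped with an isomorphism $\det E\cong I$. Let $M_d\subset\overline M_d$ be the moduli spaces of stable and of semistable sheaves.

Let $K$ be the Grothendieck group of $X$ modulo differences of points, $v\in K$ the class of these sheaves, and $v^\perp=\{u:\chi(u\cdot v)=0\}$. Let $A$ be the Albanese variety of $X$. In §1 we recall the determinant line bundles $\lambda(u)$ and a morphism $a:\overline M_d\to A$, and we combine them into a homomorphism $\Phi$.

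**Main theorem.** *There is an absolute, effectively computable constant $\kappa$ such that the following holds whenever $d\ge\nu^\kappa$.*

1. *The homomorphism $\Phi:\operatorname{Pic}(X\times X)^\sigma\oplus\mathbb Z\to\operatorname{Pic}\mathcal M_d$ is an isomorphism.*
2. *The line bundles on $M_d$ are exactly the $\lambda(u)\otimes a^*\Theta$ with $u\in v^\perp$ and $\Theta\in\operatorname{Pic}A$. There is an exact sequence*
$$0\to v^\perp\xrightarrow{\ \lambda\ }\operatorname{Pic}M_d\to\operatorname{NS}(A)\to0 .$$
*The variety $\overline M_d$ is normal, with class group $\operatorname{Pic}M_d$.*
3. *Such a line bundle extends to $\overline M_d$ if and only if $\chi(u\cdot F)=0$ for every Jordan–Hölder factor $F$ of every sheaf in $\mathcal M_d$. Thus $\overline M_d$ is locally factorial if all these factors are numerically proportional to $v$, and is not $\mathbb Q$-factorial otherwise.*

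The plan of the proof comes from [Li2] and O'Grady [OG1]. One restricts to the sheaves that are unstable on a curve $C$, moves them to the boundary by elementary transformations along $C$, and then lets $d$ grow. There are three new ingredients.

- We deform whole Quot schemes of elementary transformations into the boundary. This replaces the local topology of [Li2], and works in any rank.
- The conormal bundle of the boundary controls $p$-torsion.
- The Serre construction replaces Taubes's theorem.

## 1. Construction of line bundles on moduli spaces

We write $E(n)=E\otimes H^{\otimes n}$ and $\mu(E)=c_1(E)\cdot H/\operatorname{rk}E$. The projective bundle $\mathbb P(E)$ parametrizes rank one quotients. An open subset is *big* if its complement has codimension at least two. Passing to a big open subset does not change the Picard group of a smooth stack.

Let $\mathcal T_d\supset\mathcal M_d$ be the stack of all torsion free sheaves of rank $r$ with $c_2=d$ and an isomorphism $\det E\cong I$. Let $\mathcal E$ be its universal sheaf. The space $\overline M_d$ is the GIT quotient of the fixed determinant part of a Quot scheme, and is projective [La1, La2]. Over $M_d$ the stack $\mathcal M_d$ is a $\boldsymbol\mu_r$-gerbe. Projective bundles and relative Quot schemes of $\mathcal E$ descend to $M_d$, and we denote them by the same letters there.

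For $u\in K$ put
$$\lambda(u)=\det\bigl(R\mathrm{pr}_*(\mathcal E\otimes u)\bigr)^{-1}\in\operatorname{Pic}\mathcal T_d$$
(see [HL, §8.1]). This is trivial when $u$ is a point. It therefore depends only on $n=\operatorname{rk}u$ and $L=\det u$, and we also write $\lambda(n,L)$.

The scalars $\boldsymbol\mu_r$ act on $\lambda(u)$ with weight $-\chi(u\cdot v)$, and $\chi(k_x\cdot v)=r$. Hence $(\operatorname{rk},\det)$ identifies $v^\perp$ with the group of pairs $(n,L)$ for which $\boldsymbol\mu_r$ acts trivially on $\lambda(n,L)$.

Let $P=\operatorname{Pic}^0(X)_{\rm red}=\operatorname{Pic}^0(A)$, and let $\mathrm{alb}:X\to A$ be based at $x_0$. The same construction, applied to the Poincaré bundle on $X\times P$, gives a line bundle on $\mathcal T_d\times P$ and so a morphism $\mathcal T_d\to\operatorname{Pic}(P)$. Translating on each connected component, we obtain $a:\mathcal T_d\to A$, as in [Yo2]. It satisfies
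$$a^*\xi=\lambda(0,\xi)\qquad(\xi\in P).\tag{1.1}$$
On $\mathcal M_d$ it factors through $\overline M_d$.

**Lemma 1.1.** *Let $N\ge2$ and $\mathrm{alb}_N(x_1,\dots,x_N)=\sum\mathrm{alb}(x_i)$. The map $(L,\Theta)\mapsto L^{\boxtimes N}\otimes\mathrm{alb}_N^*\Theta$ sends $\operatorname{Pic}X\oplus\operatorname{Pic}A$ onto $\operatorname{Pic}(X^N)^{\mathfrak S_N}$. Its kernel is $\{(\xi^{-1},\xi):\xi\in P\}$.*

*Proof.* By the theorem of the cube, an invariant line bundle is uniquely of the form $L^{\boxtimes N}\otimes\bigotimes_{i<j}p_{ij}^*B$, with $B$ symmetric and trivial on $x_0\times X$. Such $B$ correspond to symmetric homomorphisms $A\to P$. For $\mathrm{alb}_N^*\Theta$ this homomorphism is $\phi_\Theta$. The map $\Theta\mapsto\phi_\Theta$ identifies $\operatorname{NS}(A)$ with the group of symmetric homomorphisms [Mu, §§20, 23]. ∎

By (1.1) and the lemma, the formula
$$\Phi\bigl(L^{\boxtimes2}\otimes\mathrm{alb}_2^*\Theta,\ n\bigr)=\lambda(n,L)\otimes a^*\Theta$$
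defines a homomorphism to $\operatorname{Pic}\mathcal T_d$. We call the line bundles in its image *tautological*.

We next decide which of them descend to $\overline M_d$. The usual descent lemma requires characteristic zero, so we argue directly.

**Proposition 1.2.** *Let $u\in v^\perp$. Then $\lambda(u)$ descends to $\overline M_d$ if and only if $\chi(u\cdot F)=0$ for all Jordan–Hölder factors $F$ of members of $\mathcal M_d$.*

*Proof.* Suppose $F\oplus F'\in\mathcal M_d$, with ranks $r_1,r_2$. The automorphisms $(t^{r_2},t^{-r_1})$ act on $\lambda(u)$ with weight $-r\chi(u\cdot F)$. So the condition is necessary.

Conversely, let $E_0=\bigoplus F_i^{m_i}$ be polystable, with the $F_i$ stable and distinct. It suffices to trivialize $\lambda(u)$ on an open neighborhood of $E_0$ in $\mathcal M_d$, because such a neighborhood contains the preimage of a neighborhood in $\overline M_d$.

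We use two results of [AK], valid for $m\gg n\gg0$:

- The Kronecker modules $H^0(F_i(n))\oplus H^0(F_i(m))$ are stable and pairwise non-isomorphic.
- Some matrix $\theta$ over $H^0(\mathcal O(m-n))$ induces an isomorphism $H^0(E_0(n))^\alpha\to H^0(E_0(m))^\beta$.

Having fixed $n$, write $u=V_+-V_-$. Choose the bundles $V_\pm$ so positive that $F_i\otimes V_\pm$ has no higher cohomology and
$$H^0(F_i(n))\otimes\operatorname{Hom}(\mathcal O(n),V_\pm)\to H^0(F_i\otimes V_\pm)$$
is onto. Then take $m$ so large that $V_\pm$ embeds in a sum of copies of $\mathcal O(m)$. Put $V=\mathcal O(n)\oplus V_+\oplus V_-\oplus\mathcal O(m)$.

Near $E_0$ the spaces $H^0(E\otimes V)$ form a vector bundle. On it act $\operatorname{End}V$ and the entries of $\theta^{-1}$. Let $R$ be the free algebra on these operators.

Consider an $R$-submodule of $H^0(F_i\otimes V)$. Its components in degrees $n$ and $m$ form a Kronecker submodule on which $\theta$ is bijective. By stability, this Kronecker submodule is zero or everything. By the choice of $V_\pm$ and $m$, the same then holds for the $R$-submodule. So the $H^0(F_i\otimes V)$ are simple and pairwise non-isomorphic.

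By the density theorem, some element of $R$ induces isomorphisms $H^0(F_i\otimes V_+)\to H^0(F_i\otimes V_-)$ for all $i$. Its determinant trivializes $\lambda(u)$ near $E_0$. ∎

## 2. Injectivity of the homomorphism $\Phi$

Let $E$ be a vector bundle, and let $E'=\ker(E\to k_x)$ vary over $\mathbb P(E)$. Additivity of determinants gives
$$\lambda(n,L)=\mathcal O_{\mathbb P(E)}(n)\otimes L,\qquad a(E')=a(E)+\mathrm{alb}(x),\tag{2.1}$$
the second up to the chosen normalizations of $a$. We test $\Phi$ on the family used in [Li3].

**Proposition 2.1.** *Suppose $\mathcal M_{d-2}$ contains a $\mu$-stable vector bundle $E$. Then $\Phi$ is injective, as a map to $\operatorname{Pic}\mathcal M_d$.*

*Proof.* The kernels of the quotients $E\to k_x\oplus k_y$, $x\ne y$, give a morphism to $\mathcal M_d$ from a big open subset of $\mathbb P(E)^2$. By (2.1), $\lambda(n,L)\otimes a^*\Theta$ pulls back to
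$$\mathcal O(n,n)\otimes L^{\boxtimes2}\otimes\mathrm{alb}_2^*\Theta',$$
where $\Theta'$ is a translate of $\Theta$. If this is trivial, then $n=0$. By Lemma 1.1, also $\Theta'\in P$ and $L=\Theta'^{-1}$. Elements of $P$ are translation invariant, so $\Theta=\Theta'$. ∎

We shall also need the corresponding fact about the Hilbert scheme, due to Fogarty [Fo]. We include a proof valid in all characteristics.

**Lemma 2.2.** *For $N\ge2$, the group $\operatorname{Pic}X^{[N]}$ is generated by the determinants of the tautological bundles $L^{[N]}$, $L\in\operatorname{Pic}X$, and by pullbacks under the sum map $X^{[N]}\to A$.*

*Proof.* Restrict to the big open set of subschemes supported on at least $N-1$ points. It is the $\mathfrak S_N$-quotient of the blowup, along the diagonals, of a big open subset of $X^N$. If $G$ is the total exceptional divisor, then $\det L^{[N]}$ pulls back to $L^{\boxtimes N}(-G)$.

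By Lemma 1.1 we may therefore twist a given line bundle so that its pullback is trivial. The group $\mathfrak S_N$ acts on a trivializing section by a character. Transpositions have fixed points, so this character is trivial and the section descends. ∎

## 3. The moduli spaces for large $d$

This section adapts the method of O'Grady [OG1]; see also [GL], [HL, Ch. 9] and, in positive characteristic, Langer [La3]. Its conclusions are essentially known. We give proofs because we need them in a particular uniform form.

A quantity is *bounded*, written $O(1)$, if its absolute value is at most $\nu^\kappa$ for some absolute computable $\kappa$. We call $d$ *large* if it exceeds a suitable bounded quantity. When a statement involves bounded parameters, the exponents in its conclusion depend computably on theirs.

Put $\Delta=2\operatorname{rk}\cdot c_2-(\operatorname{rk}-1)c_1^2$. We quote two results of Langer for torsion free sheaves $E,F$ of ranks $s,s'$.

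**(A)** $h^0(E)\le sH^2\bigl(\max\{\mu_{\max}(E)/H^2,0\}+s+2\bigr)^2$ [La2].

**(B)** Suppose $T_X(b)$ is globally generated, $b\ge0$. Then
$$\mu_{\max}(E\otimes F/\text{torsion})\le\mu_{\max}(E)+\mu_{\max}(F)+(s+s')bH^2.$$
If $E$ is $\mu$-semistable, then $\Delta(E)\ge-s^4b^2H^2$ [La1].

**Lemma 3.1.**

1. *A torsion free sheaf with bounded rank, degree, $\mu_{\max}$ and Euler characteristic has bounded regularity.*
2. *If $E,F$ have bounded ranks and Harder–Narasimhan slopes, then $\hom(E,F)$ and $\operatorname{ext}^2(E,F)$ are bounded, and $\Delta(E)\ge-O(1)$.*

*Proof.* By (A), Serre duality and Riemann–Roch, $h^i(E(n))$ is bounded for bounded $n$. So $h^0(E|_C)$ is bounded for a general $C\in|H|$. Hence the slopes of $E|_C$ are bounded, and so is its regularity. Beyond that regularity, $h^1(E(n))$ decreases strictly until it vanishes, by Mumford's argument. This proves (1).

In particular $\mathcal O_X$, $K_X^{\pm1}$ and $I^{\pm1}$ have bounded regularity. Since $\Omega_X(2)$ is globally generated and $T_X=\Omega_X\otimes K_X^{-1}$, we may take $b$ bounded in (B). Now (2) follows from (A), (B) and the Hodge index theorem. ∎

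Let $\mathcal C_E$ be the fiber of the trace $R\mathcal Hom(E,E)\to\mathcal O_X$. Determinants and traces are compatible in deformation theory, in every characteristic [LO]. Therefore $\mathbb H^0(\mathcal C_E)$ and $\mathbb H^1(\mathcal C_E)$ are the infinitesimal automorphisms and deformations of $E\in\mathcal T_d$, and a miniversal deformation is cut out by at most $\dim\mathbb H^2(\mathcal C_E)$ equations.

So every component of $\mathcal T_d$ has dimension at least
$$\delta_d=2rd-(r-1)I^2-(r^2-1)\chi(\mathcal O_X),$$
and $\mathcal T_d$ is a local complete intersection where equality holds.

Let $M_d^\mu$ be the moduli space of $\mu$-stable sheaves. By Lemma 3.1 its embedding dimension is everywhere at most $\delta_d+c_0$, with $c_0$ bounded, for all $d$. For a subvariety $V\subset M^\mu_d$ put $c(V)=\delta_d-\dim V$. Thus $c(V)\ge-c_0$.

**Definition 3.2.** A sheaf $E\in\mathcal T_d$ is *$e$-stable* if $\mu(F)<\mu(E)-e$ for all subsheaves $F$ of rank strictly between $0$ and $r$. It is *$e$-good* if moreover every homomorphism $E^{\vee\vee}\to E^{\vee\vee}(e)$ is multiplication by a section of $\mathcal O(e)$.

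Both conditions are open and depend only on $E^{\vee\vee}$. We write $\mathcal M^e_d$ and $M^e_d$ for the stack and the space of $e$-good sheaves. We write $\partial$ for the closed subset of sheaves that are *singular*, that is, not locally free. The open substack $\mathcal T_d(e)\subset\mathcal T_d$ is defined by $\mu_{\max}\le\mu+e$.

Let $\mathbb P_d=\mathbb P(\mathcal E)$ over $\mathcal M^e_{d-1}\times X$. Taking kernels gives $\pi:\mathbb P_d\to\mathcal M^e_d$. This map is proper with image $\partial$. The points over $E$ with quotient at $x$ form the projective space of lines in $\operatorname{Ext}^1(k_x,E)$.

Let $C\in|mH|$ be smooth, and let $D$ be $C$ or $2C$. Let $\mathcal B$ be the stack of sheaves on $D$ of projective dimension at most one and rank $r$, with an isomorphism $\det\cong I|_D$. Let $\rho:\mathcal M_d^e\to\mathcal B$ be restriction. Let $\mathbb P^*_d\subset\mathbb P_d$ be the open set where $x\notin C$.

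**Lemma 3.3.** *For bounded $m$ there is a bounded $e_0$ such that the following holds for $e\ge e_0$ and all $d$.*

1. *$\mathcal M_d^e$ is smooth of dimension $\delta_d$, and $\partial$ has codimension $r-1$.*
2. *$\mathbb P_d$ is smooth. Its points $(E,x,E\to k_x)$ with $E$ locally free at $x$ form a big open set.*
3. *The maps $\rho$ and $\rho\pi:\mathbb P_d^*\to\mathcal B$ are smooth.*

*Proof.* The dual of $\mathcal H^0(\mathcal C_E)$ is $\mathcal End(E^{\vee\vee})/\mathcal O$. Choose $e_0$ so that, for $e\ge e_0$, we have $H^1(\mathcal O(e))=0$ and $K_X(2C)$ embeds in $\mathcal O(e)$. For $e$-good $E$, Serre duality then shows that $H^2$ vanishes for $\mathcal H^0(\mathcal C_E)$ and for its twist by $-D$.

The only other cohomology sheaf of $\mathcal C_E$ is $\mathcal H^1$, which has finite length. Hence $\mathbb H^2(\mathcal C_E)=0$, and for $x\notin C$ the map
$$\mathbb H^1(\mathcal C_E)\to\mathbb H^1(\mathcal C_E|_D)\oplus\operatorname{Hom}(\operatorname{Tor}_1(E,k_x),E\otimes k_x)\tag{3.1}$$
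is onto.

Near $(E,x)$, on a smooth chart, $\mathcal E$ is the cokernel of an $(r+j)\times j$ matrix vanishing at that point. By (3.1), $\rho$ and the entries of this matrix define a smooth map to $\mathcal B\times\mathbb A^{j(r+j)}$. So the assertions reduce to the following facts about a generic matrix. It fails to be injective in codimension $r+1$. The pairs consisting of a matrix and a hyperplane containing its image form a smooth variety, on which injectivity fails in codimension $r$. Every $x$ lies off some $C$, which finishes the proof. ∎

**Lemma 3.4.** *For bounded $e$, the sheaves in $\mathcal T_d(e)$ that are not $e$-stable have dimension at most $\delta_d-d/r+O(1)$.*

*Proof.* Such a sheaf is an extension $0\to E_1\to E\to E_2\to0$ of torsion free sheaves of ranks $r_1,r_2$ with bounded slopes. By Lemma 3.1, these extensions form a stack of dimension at most
$$-\chi(E_1,E_1)-\chi(E_2,E_2)-\chi(E_2,E_1)+O(1)=\delta_d+\chi(E_1,E_2)+O(1).$$
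Put $\eta=c_1(E_2)/r_2-c_1(E_1)/r_1$ and $\Delta_i=\Delta(E_i)$. Then
$$\frac{-\chi(E_1,E_2)}{r_1r_2}=\frac{\Delta_1}{2r_1^2}+\frac{\Delta_2}{2r_2^2}-\frac{\eta^2-\eta K_X}2-\chi(\mathcal O_X),\qquad\frac{\Delta(E)}r=\frac{\Delta_1}{r_1}+\frac{\Delta_2}{r_2}-\frac{r_1r_2}r\eta^2 .$$
We have $\Delta_i\ge-O(1)$, and $|\eta K_X|\le-\eta^2/2+O(1)$ by the Hodge index theorem. Therefore $-\chi(E_1,E_2)\ge\Delta(E)/2r^2-O(1)=d/r-O(1)$. ∎

Let $\Lambda$ be the descent of $\lambda(0,rH)$ to $M^\mu_d$. The next lemma is a form of results of [Li1].

**Lemma 3.5.** *Let $T\subset M_d^\mu$ be a complete subvariety.*

1. *$\Lambda|_T$ is semiample, and every curve on which it has degree zero lies in $\partial$.*
2. *Let $C\in|mH|$ be smooth of genus $g\ge2$. Let $Z_T$ be the set of $E\in T$ for which $E|_C$ is not a semistable vector bundle. Then $Z_T$ is the common zero set of $r^2g$ sections of a power of $\Lambda$.*

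*Proof.* By Faltings's criterion [Fa, Se], $E|_C$ is a semistable bundle if and only if $H^*(E|_C\otimes W)=0$ for some nonzero bundle $W$ on $C$. The determinant of cohomology is a section $\theta_W$ vanishing exactly where this fails for $W$. A power of $\theta_W$ is a section of a power of $\Lambda$. Off $Z_T$, it is pulled back from a section of an ample bundle on the moduli space $M_C$ of semistable bundles with determinant $I|_C$.

Finitely many $\theta_W$ cut out $Z_T$. Since $\dim M_C<r^2g$, so do $r^2g$ general linear combinations of suitable powers of them. This proves (2).

Every $E\in T$ restricts to a stable bundle on general curves of high degree, by the Mehta–Ramanathan theorem. So $\Lambda|_T$ is semiample.

Suppose $\Lambda$ has degree zero on a curve $B$ containing two distinct bundles $E,E'$. Choose $C$ on which both are stable and with $H^1(\mathcal Hom(E,E')(-C))=0$. A section $\theta_W$ that is nonzero at $E$ has no zero on $B$. So $B$ maps to $M_C$, and this map is constant. The resulting isomorphism $E|_C\cong E'|_C$ lifts to $X$, a contradiction. ∎

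For $E\in\mathcal T_d$, let $Q(E)$ be the reduced projective scheme of sheaves $E_1$ with
$$E(-C)\subset E_1\subset E(C)$$
and with the same Hilbert polynomial as $E$. These sheaves have determinant $I$ and $c_2=d$. The scheme $Q(E)$ is a Quot scheme of $E(C)|_{2C}$, so it depends only on $E|_{2C}$. It has the base point $E_1=E$.

Let $Q^\partial(E)$ be the closed subset where $E(C)/E_1$ has a nonzero subsheaf of finite length. All sheaves in $Q^\partial(E)$ are singular. If $E$ is $(e+2mH^2)$-stable or $(e+2mH^2)$-good, then every $E_1$ is $e$-stable or $e$-good, respectively.

**Lemma 3.6** (O'Grady). *If $E$ is singular at a point of $C$, the base point lies in $Q^\partial(E)$. If $E|_C$ is locally free but not semistable, there is a closed subset of $Q(E)$ with the following two properties. Its dimension at the base point is at least $C^2+1-g$. Every complete subvariety of it of dimension at least $r^2$ meets $Q^\partial(E)$.*

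*Proof.* The first assertion is clear. For the second, take a destabilizing sequence of bundles $0\to G\to E|_C\to G'\to0$, and let $E'=\ker(E\to G')$. Then
$$0\to G'(-C)\to E'|_C\to G\to0 .$$
Consider the Quot scheme of quotients $G_1$ of $E'|_C$ with the rank and degree of $G$. It embeds in $Q(E)$ by $E_1=\ker(E'\to G_1)(C)$. Its dimension at $G$ is at least
$$\chi(G'(-C),G)=\operatorname{rk}G\cdot\operatorname{rk}G'\cdot\bigl(\mu(G)-\mu(G')+C^2+1-g\bigr),$$
which gives the required bound.

If $G_1$ has torsion, then $E_1\in Q^\partial(E)$. A complete family of locally free quotients maps finitely to the Grassmannian of a fiber $E'_x$. Indeed, the degree of the Plücker bundle on a curve in the family does not depend on $x\in C$. So such a family has dimension less than $r^2$. ∎

**Lemma 3.7.** *Let $c$ be bounded and $d$ large. Let $V\subset M^\mu_d$ be a closed subvariety with $c(V)\le c$. Then there are $l\ge1$ and a closed subvariety $V_1\subset M^\mu_{d-l}$ as follows. The general member of $V_1$ is locally free, and every member has a subsheaf of colength $l$ in $V$. Moreover, either*

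(a) *$c(V_1)\le c(V)-l/2$, or*

(b) *$l=1$, $c(V_1)=c(V)$, and $V$ contains all colength one subsheaves of a general member of $V_1$.*

*Proof.* First we show that $V$ contains a singular sheaf. Choose a bounded $m$ with $g\ge2$ and $C^2+1-g\ge c+c_0+r^2$. By Lemma 3.4, a general complete intersection $T$ of dimension $r^2g$ in the closure of $V$ in $\overline M_d$ consists of $2mH^2$-stable sheaves.

Suppose $V$ consists of bundles. By Lemma 3.5, $\Lambda|_T$ is ample and there is some $E\in Z_T$. The preimage of $V$ in the closed set of Lemma 3.6 has codimension at most $c+c_0$ at the base point, by the bound on the embedding dimension of $M_d^\mu$. So it meets $Q^\partial(E)$, a contradiction.

The singular points of the universal sheaf form a degeneracy locus of codimension at most $r+1$ in $V\times X$, finite over $V$. So the singular sheaves in $V$ have a component of codimension at most $r-1$. Let $l$ be the generic length of $E^{\vee\vee}/E$ on it, and let $V_1$ be the closure of the corresponding set of double duals. By properness of the relative Quot scheme, every member of $V_1$ has a subsheaf of colength $l$ in $V$.

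The length $l$ quotients of a rank $r$ bundle form a scheme of dimension $(r+1)l$ [EL]. Hence $c(V_1)\le c(V)-(r-1)(l-1)$. If (a) fails, then $l=1$ and the general fiber over $V_1$ has dimension $r+1$. This is (b). ∎

**Proposition 3.8.** *Let $c$ and $e\ge e_0$ be bounded, and let $d$ be large.*

1. *The complement of $\mathcal M^e_d$ in $\mathcal T_d(e)$ has dimension less than $\delta_d-c$. The stack $\mathcal T_d(e)$ is a normal local complete intersection of pure dimension $\delta_d$.*
2. *For any curve $C$, every closed subvariety $V\subset M^e_d$ of codimension at most $c$ contains a sheaf singular at a point off $C$.*

*Proof.* (1) The function $h(E)=\hom(E,E(e))-h^0(\mathcal O(e))$ is upper semicontinuous on $M^\mu_d$, and bounded independently of $d$. Write $h(V)$ for its generic value on $V$.

Suppose $c(V)\le c$ and $h(V)>0$, and apply Lemma 3.7. Twisted endomorphisms extend to double duals, so $h(V_1)\ge h(V)$. In case (b) the inequality is strict, because a non-scalar endomorphism does not preserve a general hyperplane in a general fiber. So $c(\cdot)-h(\cdot)$ drops by at least $l/2$.

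This quantity is at least $-O(1)$. The total colength in any number of iterations is therefore bounded, so $d$ stays large and the lemma applies indefinitely. This is absurd. Hence the locus $h>0$ has dimension less than $\delta_d-c$.

Next consider the $\mu$-stable $E$ with $E^{\vee\vee}/E$ of length $l$ and $h(E^{\vee\vee})>0$. They have dimension at most
$$\dim\{E'\in M^\mu_{d-l}:h(E')>0\}+(r+1)l.$$
This is less than $\delta_d-c$: for $l\le c+c_0$ by what was just proved, and for $l>c+c_0$ because $\dim M^\mu_{d-l}\le\delta_d-2rl+c_0$. Together with Lemmas 3.3 and 3.4, this proves (1).

(2) Apply Lemma 3.7 repeatedly to the closure $\overline V\subset M^\mu_d$. Since $c(\cdot)\ge-c_0$, case (b) occurs after a bounded total colength. At that stage we have a sheaf singular off $C$. Its subsheaves of finite colength are also singular off $C$, so $\overline V$ contains such a sheaf. Such sheaves have codimension at most $r-1$ in $\overline V$. By (1), some of them are $e$-good. ∎

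Note that $\mathcal M^e_d$ is nonempty for large $d$. Indeed, the sheaves $\mathcal O^{r-1}\oplus(I\otimes\mathcal I_\zeta)$, with $\zeta$ of length $d$, lie in $\mathcal T_d(e')$ for a bounded $e'$.

We now introduce the Serre construction. Fix a bounded large $d_0$. Choose a bounded $n$ such that $L=I(rn)$ has positive degree and $E(n-1)$ is regular for all $E\in\mathcal M^e_{d_0}$. Let
$$d=d_0+t,\qquad t>h^0(L\otimes K_X)+1,$$
and let $N=c_2(E(n))$ for $E\in\mathcal T_d$.

Over the open set of $\zeta\in X^{[N]}$ with $H^0(\mathcal I_\zeta\otimes L\otimes K_X)=0$, the extensions
$$0\to\mathcal O^{r-1}\to E(n)\to\mathcal I_\zeta\otimes L\to0$$
form a vector bundle. Let $Y$ be its open subset where $E$ is $e$-good. It maps to $\mathcal M^e_d$.

Let $\mathbb H_j$ be the stack of sheaves $E\in\mathcal M^e_{d-j}$, together with quotients $E\to k_{x_i}$ at $j$ distinct points where $E$ is locally free. It is a fiber product of $j$ projective bundles over a big open subset of $\mathcal M^e_{d-j}\times X^j$, with tautological bundles $\mathcal O_i(1)$. It maps to $\mathcal M^e_d$ by taking kernels.

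**Lemma 3.9.** *There is a big open subset $\Sigma$ of a vector bundle over $\mathcal M^e_{d_0}\times X^t$ with the following properties. It has a map to $Y$, and a map to $\mathbb H_t$ over $\mathcal M^e_{d_0}\times X^t$. These induce the same map to $\mathcal M_d^e$. The pullback of $\mathcal O_i(1)$ to $\Sigma$ is the pullback of $L(-n)$ from the $i$-th factor $X$.*

*Proof.* Take the bundle of homomorphisms $s:\mathcal O^{r-1}\to E(n)$. The sections of $E(n)$ generate any two fibers simultaneously. So dropping rank at two given points where $E$ is locally free is a condition of codimension four. Hence the $s$ that drop rank along a curve have codimension at least two.

For all other $s$, the cokernel is torsion free, because $\mathcal O^{r-1}$ has no torsion free extension by a nonzero sheaf of finite length. It is thus $\mathcal I_\zeta\otimes L$.

Require also that $x_1,\dots,x_t$ be distinct, lie off $\zeta$, and not all lie on a curve in $|L+K_X|$. By the choice of $t$, this leaves a big open set $\Sigma$. The quotients $E(n)\to L\otimes k_{x_i}$ give the map to $\mathbb H_t$. Their common kernel is an extension of $\mathcal I_{\zeta\cup\{x_1,\dots,x_t\}}\otimes L$ by $\mathcal O^{r-1}$, which gives the map to $Y$. ∎

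**Corollary 3.10.** *For bounded $e\ge e_0$ and large $d$, the stack $\mathcal T_d(e)$ is irreducible.*

*Proof.* Let $V$ be a connected component of $\mathcal M^e_d$. It meets $\partial$, and $\mathbb P_d\to\mathcal M^e_{d-1}$ is proper with connected fibers. So $V$ contains all colength one subsheaves of all members of some component of $\mathcal M^e_{d-1}$. Descending to $d_0$, we see that $V$ meets the image of $\Sigma$, hence that of $Y$. But $Y$ is irreducible. ∎

In particular, for large $d$ the varieties $\mathbb P_d$ and $\partial\subset M^e_d$ are irreducible. The variety $\overline M_d$ is normal, and $M^e_d$ is big in it. Any two points of $M^e_d$, or of $\partial$, lie on a complete curve in that set. It follows that regular functions on $M_d^e$ and on $\mathbb P_d$ are constant.

## 4. Line bundles trivial along the boundary

Fix a bounded $m$ and a smooth $C\in|mH|$ with $g\ge2$ and $C^2+1-g\ge r^2$. Take $e=e_0$ from Lemma 3.3, and put $e'=e+2mH^2$ and $M=M^e_d$. This section proves the following Lefschetz theorem.

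**Theorem 4.1.** *For large $d$, the map $\pi^*:\operatorname{Pic}M\to\operatorname{Pic}\mathbb P_d$ is injective.*

Let $\mathcal L$ be in the kernel. It has degree zero on every complete curve in $\partial$. We show in turn that $\mathcal L$ is numerically trivial on a complete intersection, that it is torsion, and that it cannot have prime order.

Let $T\subset\overline M_d$ be a general complete intersection of dimension $r^2g+2$. By Proposition 3.8 it lies in $M^{e'}_d$, and it is smooth.

Consider sheaves $G$ of rank $r$ and determinant $I|_C$ on $C$. Those having a subsheaf $G'$ with $r\deg G'-\operatorname{rk}G'\cdot\deg G\ge j$ have codimension at least $j$. This follows from the usual formula for the codimension of Harder–Narasimhan strata, with torsion as the first step. Since restriction to $C$ is smooth, $T$ avoids this locus for $j>\dim T$.

So for $E\in T$, the sheaf $E|_C$ has bounded torsion, and bounded slopes modulo torsion. Consequently $F=E|_{2C}$ has bounded $\hom(F,F)$ and $\operatorname{ext}^1(F,F)$. The locally closed point $F$ of $\mathcal B$, with $D=2C$, therefore has bounded codimension $c_F$.

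Let $V\subset\mathcal M^{e'}_d$ be the connected component of $\rho^{-1}(F)$ containing $E$. It is smooth, of codimension $c_F$. Let $V^*\subset V$ consist of the sheaves singular at a point off $C$.

**Lemma 4.2.** *The set $V^*$ is nonempty. A morphism from $V$ to an abelian variety that vanishes on $V^*$ is zero.*

*Proof.* We work throughout with $e'$-good sheaves. Let $\mathcal F$ be the closure of the point $F$ in the image of $\rho$. By Proposition 3.8(2), the preimage of $\overline V$ in $\mathbb P_d^*$ is nonempty. Its components have codimension at most $c_F$, and they map into $\mathcal F$. As $\mathbb P^*_d\to\mathcal B$ is smooth, their generic points map to $F$. This gives $V^*\ne\emptyset$.

Suppose $f$ vanishes on $V^*$ but not on $V$. Choose a divisor $\Theta$ in the abelian variety that meets $f(V)$ and misses $0$. Let $V'$ be the closure of a component of $f^{-1}(\Theta)$. Its preimage in $\mathbb P_d^*$ is nonempty, of codimension at most $c_F+1$.

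The normalization $\mathcal F'$ of $\mathcal F$ is smooth in codimension one. So there is $z\in\mathbb P^*_d$ with $\pi(z)\in V'$ such that $\mathcal F'$ is smooth at all points over $\rho\pi(z)$.

The stack $\mathcal W=\mathcal M^{e'}_d\times_{\mathcal B}\mathcal F'$ is finite over $\mathcal M_d^{e'}$ and contains $V$ as an open subset. Choose $w\in\mathcal W$ over $\pi(z)$ in the closure of $f^{-1}(\Theta)$. Then $\mathcal W$ is smooth at $w$. By Weil's extension theorem $f$ extends to $w$, and $f(w)\in\Theta$.

On the other hand, $\mathbb P^*_d\times_{\mathcal B}\mathcal F'$ is smooth over $\mathcal F'$. So $(z,w)$ is a limit of points lying over $F$, and $w$ lies in the closure of $V^*$. Hence $f(w)=0$, a contradiction. ∎

Let $\widetilde V$ be the space of pairs consisting of a point of $V$ and an isomorphism of its restriction to $2C$ with $F$. This is a torsor over $V$ under the connected linear group $\operatorname{Aut}F$. Since $Q(E)$ depends only on $F$, we obtain a morphism
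$$\Psi:\widetilde V\times Q(E)\to M.$$
It has three properties.

- At some point of $\widetilde V$ it restricts to the natural map $\psi:Q(E)\to M$.
- It sends $\widetilde V\times Q^\partial(E)$ into $\partial$.
- If $w\in\widetilde V$ lies over $V^*$, then $\Psi(w,\cdot)$ lifts to $\mathbb P_d$. Indeed, enlarge the sheaf by length one at a singular point off $C$, and apply the same modifications along $C$.

The schemes $Q(E)$ for $E\in T$ are the fibers of a proper family $\mathcal Q\to T$. It has a base section, a closed subset $\mathcal Q^\partial$, and a morphism $\psi:\mathcal Q\to M$. By Lemma 3.6,
$$\text{for }E\in Z_T,\text{ a component of }Q(E)\text{ through the base point meets }Q^\partial(E).\tag{4.1}$$

**Lemma 4.3.** *$\mathcal L$ is numerically trivial on $T$.*

*Proof.* Let $\Gamma\to Q(E)$ be a smooth projective curve. Then $\Psi^*\mathcal L$ defines a morphism $\widetilde V\to\operatorname{Pic}\Gamma$ vanishing over $V^*$. It lands in the Jacobian. It descends to $V$, because the fibers of $\widetilde V\to V$ are rational. By Lemma 4.2 it is zero. Thus *$\psi^*\mathcal L$ is trivial on $\Gamma$.*

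Now let $B$ be a curve in $Z_T$ not contained in $\partial$. Apply (4.1) at its geometric generic point, and join the base point to a point of $Q^\partial$ by a curve. After a finite base change, we obtain a smooth projective surface $S$, fibered over $B$ and mapping to $\mathcal Q$, with two sections. One section is the base section, and the other maps into $\mathcal Q^\partial$.

The pullback of $\mathcal L$ to $S$ is trivial on all smooth fibers, so it is represented by a vertical divisor. It has degree zero on every component of every fiber. By Zariski's lemma it is numerically a rational multiple of a fiber. So it has the same degree on both sections, and this degree is zero. Thus $\mathcal L$ is numerically trivial on $Z_T$.

By Lemma 3.5(2), a multiple of the class $\Lambda^{r^2g}\cap[T]$ is supported on $Z_T$. Therefore
$$\mathcal L\cdot\mathcal L'\cdot\Lambda^{r^2g}\cdot T=0\qquad\text{for all }\mathcal L'\in\operatorname{Pic}T.\tag{4.2}$$
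By Lemma 3.5(1), $\Lambda$ defines a birational contraction of $T$ that is an isomorphism off $\partial$.

Let $B\not\subset\partial$ be any curve in $T$. By Bertini's theorem, $r^2g$ general divisors of high degree through the image of $B$ cut out an irreducible surface in the contraction. Let $S\supset B$ be its strict transform. Then $\Lambda^{r^2g}\cap[T]$ is a positive multiple of $[S]$ plus a cycle supported on $\partial$.

So (4.2) gives $\mathcal L\cdot\mathcal L'\cdot S=0$ for all $\mathcal L'$. Take first $\mathcal L'$ ample and then $\mathcal L'=\mathcal L$. The Hodge index theorem on a resolution of $S$ gives $\mathcal L\cdot B=0$. ∎

**Lemma 4.4.** *$\mathcal L$ is torsion.*

*Proof.* Extend the powers of $\mathcal L$ to reflexive sheaves on $\overline M_d$. Their restrictions to $T$ all have the same Hilbert polynomial. So their own Hilbert polynomials have the same three leading coefficients. Reflexive sheaves of rank one with these coefficients fixed form a bounded family [La1, Theorem 4.4]. Hence some positive power $\mathcal L^n$ is algebraically trivial on $M$.

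Such an equivalence is given by a line bundle on the product of $M$ with a smooth curve, which we may complete since $M$ is smooth. Mapping $M$ to the Jacobian of that curve, we get $\mathcal L^n=f^*\xi$. Here $f:M\to A'$ is a morphism to an abelian variety and $\xi\in\operatorname{Pic}^0A'$. We may assume that the differences of points of $f(M)$ generate $A'$.

Then the differences of points of $f(\partial)$ also generate $A'$. Otherwise there would be a nonconstant map from $M$ to a quotient of $A'$ that is constant on $\partial$. Pulling back a divisor would give a divisor of $M$ missing $\partial$, contrary to Proposition 3.8(2).

So finitely many complete curves in $\partial$ generate $A'$. The bundle $\xi$ is trivial on finite covers of these curves, since $\pi^*\mathcal L$ is trivial. Thus $\xi$ is torsion. ∎

**Lemma 4.5.** *$\mathcal L$ does not have prime order $\ell\ne p$.*

*Proof.* Otherwise $\mathcal L$ defines a connected étale $\boldsymbol\mu_\ell$-cover $\widetilde M\to M$. Units on $\mathbb P_d$ are constant, so the cover has a section $s$ over $\mathbb P_d$.

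We first show that $s$ descends to $\partial$. Consider two points of $\mathbb P_d$ over the same sheaf. If their quotients are at the same point of $X$, they lie in one projective space, and $s$ agrees on them.

If their quotients are at distinct points $x,y$, the pair comes from a quotient $E'\to k_x\oplus k_y$ with $E'\in M^e_{d-2}$. The space of such ordered data is connected. So the ratio of the two values of $s$ is a constant $\epsilon$. A sheaf with three singular points gives $\epsilon^2=\epsilon$, so $\epsilon=1$.

The image of $s$ is closed, by properness of $\pi$. Its translates partition the cover over $\partial$. So $s$ is a section over $\partial$.

Next fix $E\in Z_T$, and let $Q_0$ be the connected component of $Q(E)$ through the base point. By (4.1) it meets $Q^\partial(E)$. Pull the cover back by $\Psi$ to $\widetilde V\times Q_0$. There $s$ trivializes it on $\{w\}\times Q_0$ for $w$ over $V^*$, and on $\widetilde V\times\{q\}$ for every $q\in Q_0\cap Q^\partial(E)$.

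Since $Q_0$ is proper, $\pi_1(\widetilde V\times Q_0)=\pi_1(\widetilde V)\times\pi_1(Q_0)$ [SGA1, X.1.7]. So the cover is trivial, and all these partial sections lie in one sheet. In particular, the cover of $Q_0$ is trivial, and exactly one of its sheets meets $s(Q^\partial(E))$. Evaluating that sheet at the base point selects one point of $\widetilde M$ over $E$.

The selected points form a closed set. Indeed, in $\psi^*\widetilde M\to T$, the union of the connected components of fibers that meet $s(\mathcal Q^\partial)$ is closed, by Stein factorization. The translates of the selected set then partition the preimage of $Z_T$, which is therefore disconnected.

However, the preimage $\widetilde T$ of a general $T$ is irreducible by Bertini's theorem. A base point free power of $\Lambda$ maps it onto a variety of dimension $r^2g+2$ in a projective space. The preimage of $Z_T$ is the preimage of a linear subspace of codimension at most $r^2g$. For a complete irreducible variety, the preimage of a linear subspace is nonempty and connected whenever its codimension is less than the dimension of the image [Jo, Théorème 7.1]. This is a contradiction. ∎

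It remains to exclude order $p$. For a bundle $E$, let $\tau$ be the relative tangent bundle of $\mathbb P(E)\to X$, and put $\mathcal J=\tau\otimes K_X$.

**Lemma 4.6.** *Let $d$ be large. Each of the following bundles on $\mathbb P(E)$ has no nonzero section when $E\in M^e_{d-1}$ is general:*
$$\operatorname{Sym}^j\mathcal J\otimes\mathcal J\quad(j\ge0),\qquad\operatorname{Sym}^j\mathcal J\otimes G\quad(j\ge2,\ G=\mathcal O,\ \Omega_X,\ \tau^\vee).$$

*Proof.* We first construct one bundle $E_0$ with determinant $I$ for which all these vanishings hold. Choose a bounded multiple $b>0$ of $r$ such that $I^{\pm1}(b)$, $K_X^{-1}(b)$ and $T_X(b)$ are globally generated. Put $n=7b$ and $I'=I^{-1}(b)$.

Choose general $z_0,z_1\in H^0(\mathcal O(n))$ and a general $y:I'\to\mathcal O((r-1)n)$. Let $U$ be the kernel of the surjection
$$(z_0^{r-1},z_0^{r-2}z_1,\dots,z_1^{r-1},y):\ \mathcal O^r\oplus I'\to\mathcal O((r-1)n).\tag{4.3}$$
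A twist $E_0$ of $U^\vee$ has determinant $I$, and $\mathbb P(E_0)$ is the bundle of lines in $U$.

A general point of $\mathbb P(E_0)$, lying over $x$, is spanned by the value at $x$ of some
$$w=(w_0,w_1)\in k^r\oplus H^0(I'),\qquad w_0\ne0,\quad w_1(x)\ne0 .$$
The image of $w$ under (4.3) vanishes along some irreducible curve through $x$. Let $\Gamma$ be its normalization. On $\Gamma$, the section $w$ spans a trivial line subbundle of $U$. It thus lifts $\Gamma$ to $\mathbb P(E_0)$ through the given point, with $\tau|_\Gamma=U/\mathcal O$.

The linear syzygies among the monomials in (4.3) give a map $\mathcal O(-n)^{r-1}\to\tau|_\Gamma$. It is an isomorphism at $x$, and its determinant is a section of $I'$. So on $\Gamma$ we have
$$\mathcal O(-n)^{r-1}\subset\tau\subset\mathcal O(-n)^{r-1}\otimes I' .$$
Also $I'\subset\mathcal O(2b)$, $K_X\subset\mathcal O(b)$ and $\Omega_X\subset\mathcal O(b)^2$ on $\Gamma$. Therefore
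$$\mathcal J\subset\mathcal O(-4b)^{r-1},\qquad\tau^\vee\subset\mathcal O(7b)^{r-1}.$$
Each listed bundle thus embeds on $\Gamma$ in a sum of negative line bundles. So its sections vanish at a general point of $\mathbb P(E_0)$, and hence identically.

The slopes and Chern numbers of $E_0$ are bounded. So $E_0$ has a subsheaf of finite colength in $\mathcal T_{d-1}(e'')$ for a bounded $e''$, and this stack is irreducible. A nonzero section for general $E$ would specialize along a curve in this stack. It would give a nonzero section on $\mathbb P(E_0)$ over the complement of a finite subset of $X$. That section extends to $\mathbb P(E_0)$, which is impossible. ∎

**Lemma 4.7.** *If $p>0$, then $\mathcal L$ does not have order $p$.*

*Proof.* Let $\partial^0\subset\partial$ be the open set where $E^{\vee\vee}/E$ has length one. Such a sheaf is $\mathcal O^{r-1}\oplus\mathfrak m_x$ near its singular point.

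By (3.1), the $r+1$ entries of a local presentation cut out a smooth subscheme of $M\times X$. Its fiber over $E$ is the reduced point $x$, so it embeds in $M$ near $E$, with image $\partial^0$. Along it, the universal sheaf is locally the sum of $\mathcal O^{r-1}$ and the ideal of a section. Taking double duals therefore identifies $\partial^0$ with the part of $\mathbb P_d$ lying over locally free sheaves.

The normal space to $\partial^0$ at $E$ is
$$\operatorname{Hom}(\operatorname{Tor}_1(E,k_x),E\otimes k_x)/T_xX.$$
Let $0\to E'_x\to E^{\vee\vee}\otimes k_x\to E''_x\to0$ be the quotient defining $E$. The Koszul complex gives $\operatorname{Tor}_1(E,k_x)=E''_x\otimes K_X$ and
$$0\to E''_x\otimes\Omega_X\to E\otimes k_x\to E'_x\to0.$$
The image of $T_xX$ is the part coming from the first term. Hence, if $J$ is the ideal of $\partial^0$, the conormal bundle $J/J^2$ restricts to $\mathcal J$ on each $\mathbb P(E^{\vee\vee})$.

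Suppose $\mathcal L^p=\mathcal O$. For local generators $s_\alpha$ of $\mathcal L$, put $f_\alpha=s_\alpha^p$. The forms $df_\alpha/f_\alpha$ glue to a form $\omega$ on $M$. If $\omega=0$, then the $f_\alpha$ are $p$-th powers and $\mathcal L$ is trivial. So assume $\omega\ne0$.

Choose a trivialization $s$ of $\pi^*\mathcal L$ with $s^p=1$. Near $\partial^0$, choose the $s_\alpha$ to lift $s$. Then $f_\alpha\in1+J$ and $f_\alpha/f_\beta\in1+J^p$. So the functions $f_\alpha-1$ define a global section of $J/J^2$, which vanishes by Lemma 4.6. Thus $f_\alpha\in1+J^2$.

The leading term of $\omega$ along $\partial^0$ is therefore a nonzero section of $\operatorname{Sym}^j(J/J^2)\otimes\Omega_M$ for some $j\ge1$. If $j=1$, it lies in $J/J^2\otimes J/J^2$.

On the fiber $\mathbb P(E)$ of $\partial^0$ over a bundle $E\in M^e_{d-1}$, the bundle $\Omega_M$ is filtered by $\mathcal J$, a trivial bundle, $\Omega_X$ and $\tau^\vee$. By Lemma 4.6 the leading term vanishes on the general fiber, a contradiction. ∎

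*Proof of Theorem 4.1.* The kernel of $\pi^*$ is a torsion group by Lemma 4.4. It has no element of prime order by Lemmas 4.5 and 4.7. ∎

## 5. Surjectivity of $\Phi$

Keep $e$ as in §4. Choose a bounded $d_0$ so large that Corollary 3.10 and Theorem 4.1 hold from $d_0-1$ on. Use this $d_0$ in the Serre construction of §3, with its notation $n,L,t,Y,\Sigma$.

**Proposition 5.1.** *If $d=d_0+t$ with $t>h^0(L\otimes K_X)+1$, then every line bundle $\mathcal L$ on $\mathcal M_d^e$ is tautological.*

*Proof.* The variety $Y$ is open in a vector bundle over an open subset of $X^{[N]}$. So $\operatorname{Pic}X^{[N]}\to\operatorname{Pic}Y$ is onto.

On $Y$ we have $\lambda(u)=\det\bigl((u\otimes L(-n))^{[N]}\bigr)$, and $a$ is a translate of the sum map. By Lemma 2.2 we may twist $\mathcal L$ by a tautological bundle so that it is trivial on $Y$. We show that it is then trivial.

*First, $\mathcal L$ is trivial on $\mathbb H_t$.* By symmetry, its pullback to $\mathbb H_t$ has the form $\mathcal L'\otimes\bigotimes_i\mathcal O_i(q)$, with $\mathcal L'$ coming from $\mathcal M^e_{d_0}\times X^t$. It is trivial on $\Sigma$, and $\operatorname{Pic}(\mathcal M^e_{d_0}\times X^t)=\operatorname{Pic}\Sigma$. By Lemma 3.9,
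$$\mathcal L|_{\mathbb H_t}=\bigotimes_{i=1}^t\bigl(\mathcal O_i(1)\otimes p_i^*L(-n)^{-1}\bigr)^{q}.\tag{5.1}$$
Map $\mathbb H_{t+1}$ to $\mathbb H_t$ by performing the modification at $x_{t+1}$ first. By (5.1), $\mathcal L$ has degree $0$ on the lines in the last projective factor, and degree $q$ on the lines in the other factors. The map $\mathbb H_{t+1}\to\mathcal M^e_d$ is symmetric in all $t+1$ factors. So $q=0$.

In particular $\boldsymbol\mu_r$ acts trivially on $\mathcal L$. Also, $\mathcal L$ has degree zero on the lines in the projective factors of every $\mathbb H_j$, $j\le t$. So its pullback to $\mathbb H_j$ comes from a unique line bundle $\mathcal L_j$ on $M^e_{d-j}\times X^j$. We have $\mathcal L_0=\mathcal L$, and $\mathcal L_t$ is trivial.

*Next, if $\mathcal L_{j+1}$ is trivial, then so is $\mathcal L_j$.* By Lemma 3.3, on a big open subset of $\mathbb P_{d-j}\times X^j$ the points $x_1,\dots,x_{j+1}$ are distinct and the sheaf is locally free at them. On this subset the pullbacks of $\mathcal L_j$ and $\mathcal L_{j+1}$ agree, because both give $\mathcal L$ on $\mathbb H_{j+1}$. So $\mathcal L_j$ is trivial on $\mathbb P_{d-j}\times X^j$.

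By Theorem 4.1, $\mathcal L_j$ is then trivial on $M^e_{d-j}\times\{x\}$ for every $x\in X^j$. It is also trivial on $\{E\}\times X^j$ for $E\in\partial$. Join any other point to such an $E$ by a complete curve, and apply the seesaw theorem. This shows that $\mathcal L_j$ is trivial on $\{E\}\times X^j$ for all $E$. A second application of the seesaw theorem shows that $\mathcal L_j$ is trivial.

By descending induction on $j$, the bundle $\mathcal L$ is trivial. ∎

*Proof of the Main theorem.* The integer $d_0+h^0(L\otimes K_X)$ is bounded. So all the preceding results hold for $d\ge\nu^\kappa$, with $\kappa$ absolute and computable.

The stack $\mathcal M_d$ is normal, and $\mathcal M^e_d$ is a big open subset of it. So restriction is injective on Picard groups. It is surjective by Proposition 5.1, since tautological bundles are defined on all of $\mathcal M_d$. Hence $\Phi$ is onto. It is injective by Proposition 2.1, whose hypothesis holds by Lemma 3.3(1). This proves (1).

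The same argument applies to the stable locus of $\mathcal M_d$. A line bundle on this gerbe descends to $M_d$ exactly when $\boldsymbol\mu_r$ acts trivially on it. By §1, these bundles are the $\lambda(u)\otimes a^*\Theta$ with $u\in v^\perp$. The exact sequence now follows from (1), Lemma 1.1 and (1.1). The class group of $\overline M_d$ is $\operatorname{Pic}M^e_d=\operatorname{Pic}M_d$. This proves (2).

The bundles $a^*\Theta$ are defined on $\overline M_d$. So the criterion in (3) is Proposition 1.2. The condition it imposes on $u$ holds for a nonzero multiple of $u$ only if it holds for $u$. It holds for all $u\in v^\perp$ exactly when every factor $F$ is numerically proportional to $v$. This proves (3). ∎

**Remark.**

1. For $r\ge3$ the singular sheaves have codimension at least two, so the moduli space of stable vector bundles has the same Picard group as $M_d$. For $r=2$ its Picard group is the quotient by the class of the irreducible divisor of singular sheaves.
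2. An ample $H$ may be replaced by a very ample multiple, which does not change the moduli spaces.
3. I have not worked out a numerical value of $\kappa$, and the bound is not claimed to be optimal. The least $d$ from which the theorem holds is not determined here.

## References

[AK] L. Álvarez-Cónsul and A. King, *A functorial construction of moduli of sheaves*, Invent. Math. 168 (2007).

[Dr] J.-M. Drézet, *Groupe de Picard des variétés de modules de faisceaux semi-stables sur $\mathbb P_2(\mathbb C)$*, Ann. Inst. Fourier 38 (1988).

[EL] G. Ellingsrud and M. Lehn, *Irreducibility of the punctual quotient scheme of a surface*, Ark. Mat. 37 (1999).

[Fa] G. Faltings, *Stable $G$-bundles and projective connections*, J. Algebraic Geom. 2 (1993).

[Fo] J. Fogarty, *Algebraic families on an algebraic surface II*, Amer. J. Math. 95 (1973).

[GL] D. Gieseker and J. Li, *Irreducibility of moduli of rank-2 vector bundles on algebraic surfaces*, J. Differential Geom. 40 (1994).

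[HL] D. Huybrechts and M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge, 2010.

[Jo] J.-P. Jouanolou, *Théorèmes de Bertini et applications*, Birkhäuser, 1983.

[La1] A. Langer, *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004).

[La2] A. Langer, *Moduli spaces of sheaves in mixed characteristic*, Duke Math. J. 124 (2004).

[La3] A. Langer, *Moduli spaces and Castelnuovo–Mumford regularity of sheaves on surfaces*, Amer. J. Math. 128 (2006).

[Li1] J. Li, *Algebraic geometric interpretation of Donaldson's polynomial invariants*, J. Differential Geom. 37 (1993).

[Li2] J. Li, *The first two Betti numbers of the moduli spaces of vector bundles on surfaces*, arXiv:alg-geom/9504010.

[Li3] J. Li, *Picard groups of the moduli spaces of vector bundles over algebraic surfaces*, arXiv:alg-geom/9504011.

[LO] M. Lieblich and M. Olsson, *Deformation theory of perfect complexes and traces*, arXiv:2104.12736.

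[Mu] D. Mumford, *Abelian varieties*, Oxford, 1970.

[OG1] K. O'Grady, *Moduli of vector bundles on projective surfaces: some basic results*, Invent. Math. 123 (1996).

[OG2] K. O'Grady, *The weight-two Hodge structure of moduli spaces of sheaves on a K3 surface*, J. Algebraic Geom. 6 (1997).

[Pe] D. Pedchenko, *The Picard group of the moduli space of sheaves on a quadric surface*, arXiv:2007.11666.

[Se] C. S. Seshadri, *Vector bundles on curves*, Contemp. Math. 153 (1993).

[SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.

[Ta] C. Taubes, *The stable topology of self-dual moduli spaces*, J. Differential Geom. 29 (1989).

[Yo1] K. Yoshioka, *The Picard group of the moduli space of stable sheaves on a ruled surface*, J. Math. Kyoto Univ. 36 (1996).

[Yo2] K. Yoshioka, *Some notes on the moduli of stable sheaves on elliptic surfaces*, Nagoya Math. J. 154 (1999).

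[Yo3] K. Yoshioka, *Moduli spaces of stable sheaves on abelian surfaces*, Math. Ann. 321 (2001).
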